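\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Haus}{\mathscr H}
\newcommand{\en}{\mathbf e}
\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\II}{I\!I}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\sign}{sign}

\title[Estimating the curvature of FBMH through their area]{Estimating the curvature of\\ free boundary minimal hypersurfaces\\ through their area}
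\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the area of an embedded minimal hypersurface, closed or with free boundary, in a compact Riemannian manifold of any dimension bounds its second fundamental form in weak $L^1$. Nothing is assumed on the Morse index or on the topology, and the exponent is optimal. We also prove that the singular set of a closed $n$-dimensional minimal hypersurface with bounded area and index $I$ has size $O(I^{6/(n-1)})$ for $n\ge8$. This improves Song's bound $O(I^{7/n})$, which was expected to be sharp.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes an a priori estimate for the curvature of an embedded minimal hypersurface $\Sigma^n$, in a compact Riemannian manifold $M^{n+1}$ with possibly empty boundary, which depends only on the area of $\Sigma$.

The classical curvature estimates all need some further information. For surfaces, area and topology control $\int_\Sigma|A|^2$ by the Gauss--Bonnet theorem, a fact at the basis of the compactness theorem of Choi--Schoen \cite{CS}. In higher dimensions one relies on stability, as in Schoen--Simon \cite{SS}, or on area minimization, as in the weak $L^7$ estimate of Naber--Valtorta \cite{NV}. Starting from the stable case, the hypersurfaces with bounded area and \emph{bounded Morse index} were described by Sharp \cite{Sharp} and Chodosh--Ketover--Maximo \cite{CKM} for $n+1\le7$, and by Edelen \cite{Edelen} for $n+1=8$.

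Much less is known when the area is bounded and the \emph{index is unbounded}, which is the regime of the doubling and desingularization constructions. For $n+1\le7$, Song \cite{Song} proved that the Betti numbers then grow at most linearly with the index, and Cordero-Misteli--Franz \cite{CF} extended this to the free boundary case (see \cite{Caniato} for a recent refinement for closed surfaces). These arguments cover $\Sigma$ by balls where it is stable, so that the curvature is again controlled through the index.

With no information on the index, one is left with the theory of stationary varifolds. There, the tilt-excess decays quadratically at almost every point, and second and higher order rectifiability hold, by the work of Sch\"atzle \cite{Schatzle}, Menne \cite{Menne} and Brena--De Lellis--Franceschini \cite{BDF}. These are statements on a single varifold at almost every point. We are not aware of any previous bound for a positive power of $|A|$ that is uniform among embedded minimal hypersurfaces of bounded area, even for surfaces in $S^3$. Our main result is such a bound, with the best possible exponent.

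\begin{theorem}\label{thm:main}
Let $(M^{n+1},g)$, $n\ge2$, be a compact Riemannian manifold with possibly empty boundary. For each $\Lambda>0$ there is $C=C(M,g,\Lambda)$ such that every smooth, compact, properly embedded, free boundary minimal hypersurface $\Sigma\subset M$ with $\Haus^n(\Sigma)\le\Lambda$ satisfies
\[
\Haus^n\big(\{x\in\Sigma: |A|(x)>\tau\}\big)\le\frac C\tau\qquad\text{for all }\tau>0 .
\]
In particular, $\int_\Sigma|A|^p$ is bounded in terms of $(M,g)$, $\Lambda$ and $p$ for every $0<p<1$.
\end{theorem}

\begin{remark}\label{rem:sharp}
If $\partial M=\emptyset$, the theorem concerns closed embedded minimal hypersurfaces. The rate $1/\tau$ cannot be improved in any dimension. Indeed, the Lawson surfaces $\xi_{k,1}\subset S^3$ \cite{Lawson} have area less than $8\pi$ and, at scale $1/k$, resemble Scherk's singly periodic surface along a great circle (see \cite{Kapouleas}). So $|A|$ is of order $k$ on a set with area of order $1/k$. For $n>2$, take the product with a flat torus $T^{n-2}$. We do not know whether $\int_\Sigma|A|$ itself is bounded.
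\end{remark}

The theorem has the following consequences for topology and index.

\begin{corollary}\label{cor:main}
In the setting of Theorem~\ref{thm:main}, the following hold with $C=C(M,g,\Lambda)$.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item $\sum_k b_k(\Sigma)+\sum_kb_k(\partial\Sigma)\le C(1+\max_\Sigma|A|)^{n-1}$.
\item If $\partial M=\emptyset$, then $\ind(\Sigma)\le C(1+\max_\Sigma|A|)^{n-1}$.
\item If $n=2$, then $\int_\Sigma|A|\le C\log(2+\ind(\Sigma))$.
\end{enumerate}
\end{corollary}

\begin{remark}
Counting balls gives the exponent $n$ in (i) and (ii), and the Cauchy--Schwarz inequality gives a square root in place of the logarithm in (iii). By the examples of Remark~\ref{rem:sharp}, (ii) is sharp for all $n$ and (i) is sharp for $n=2$. Informally, a bounded amount of area can only support as many handles of a given size as would fit along a set of codimension one in $\Sigma$.
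\end{remark}

\subsection{Idea of the proof}
Our substitute for the index is the Newtonian potential $\phi$ of the area measure of $\Sigma$. Its gradient jumps by the unit normal across $\Sigma$, so it counts sheets. When $M$ is connected, it satisfies the identity
\begin{equation}\label{eq:identity}
\int_{M\setminus\Sigma}\big(|\nabla^2\phi|^2+\Ric(\nabla\phi,\nabla\phi)\big)+\int_{\partial M}\II(\nabla\phi,\nabla\phi)=\frac{\Haus^n(\Sigma)^2}{\Haus^{n+1}(M)} .
\end{equation}
This comes from Reilly's formula \cite{Reilly} on the two sides of $\Sigma$, where the terms containing $A$ cancel as in the work of Choi--Wang \cite{CW}. A neck of size $\rho$ joins two regions where $\nabla\phi$ takes different values, so it should use an amount $\rho^{n-1}$ of the energy $\int|\nabla^2\phi|^2$. The proof has three steps.
\begin{enumerate}[label={\normalfont(\arabic*)}]
\item On average over $\Sigma$, the tilt-excess at scale $r$ is $O(r)$. Here we use that the quadratic form $(\tr X)^2-\tr(X^2)$ is a null Lagrangian, in the spirit of compensated compactness \cite{Tartar}.
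\item Every ball of radius $\rho$ where $\Sigma$ is not close to parallel planes has energy at least $c\rho^{n-1}$ nearby. Hence, in a ball where $\Sigma$ is close to parallel planes, its sheets can be cut apart at a cost controlled by the energy.
\item A single sheet then behaves like the graph of a function whose Laplacian is a finite measure, and we prove the corresponding weak $(1,1)$ estimate. The sheet need not be a graph, so we compare it with the solution of a semilinear equation of the type studied in \cite{BBC} and use Kato's inequality on $\Sigma$ itself.
\end{enumerate}
The first two steps do not follow from quantitative stratification \cite{NV}. That theory controls the points where $\Sigma$ fails to be flat at \emph{all} scales above $r$, while a small neck between two nearby sheets is invisible at larger scales.

\subsection{Higher dimensional results}
Following \cite{Song}, a \emph{singular minimal hypersurface} of a closed manifold is a stationary integral $n$-varifold of multiplicity one whose support is smoothly embedded outside a set $\Sing(\Sigma)$ of Hausdorff dimension at most $n-7$. Its index is that of the regular part. Under an area bound, Song proved that $\Haus^{n-7}(\Sing(\Sigma))\le C(1+\ind(\Sigma))^{7/n}$ (see \cite[Theorem~2]{Song} and the discussion in \cite[Section~1.2]{CF}), and he expected this to be sharp up to the constant. Step (1) applies to all stationary integral varifolds in closed manifolds, and it shows that this is not the case for any $n\ge8$.

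\begin{theorem}\label{thm:sing}
Let $(M^{n+1},g)$ be closed, with $n\ge8$. For each $\Lambda>0$ there is $C=C(M,g,\Lambda)$ such that every singular minimal hypersurface $\Sigma\subset M$ of area at most $\Lambda$ satisfies
\[
\Haus^{n-7}(\Sing(\Sigma))\le C(1+\ind(\Sigma))^{6/(n-1)} .
\]
\end{theorem}

We do not know whether this exponent is optimal.

\subsection{Structure of the article}
Sections~\ref{sec:notation} and~\ref{sec:prelim} contain notation and preliminaries, and Section~\ref{sec:potential} the proof of \eqref{eq:identity}. Step (1) is carried out in Section~\ref{sec:tilt}, step (2) in Sections~\ref{sec:flat} and~\ref{sec:sheets}, and step (3) in Section~\ref{sec:single}. The results stated above are proved in Section~\ref{sec:proof}.

\section{Notation}\label{sec:notation}

We assume, as we may, that $M$ is connected. Unless otherwise stated, $\Sigma$ is as in Theorem~\ref{thm:main}, so it is minimal and meets $\partial M$ orthogonally along $\partial\Sigma=\Sigma\cap\partial M$. We write $\mu$ for the restriction of $\Haus^n$ to $\Sigma$ and $\nu$ for a local unit normal. The outward normal of $\partial M$ is $\nn$, and $\II(X,X)=\langle\nabla_X\nn,X\rangle$.

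The letter $C$ denotes constants depending only on $(M,g,\Lambda)$, and radii are tacitly assumed small in terms of the same data. Metric balls are denoted by $B(x,r)$, and Euclidean balls in $\R^{n+1}$ and $\R^n$ by $B_r(x)$ and $B^n_r(y)$. The center is omitted when it is the origin. For two endomorphisms, or $2$-tensors, we set
\[
q(X,Y)=\tr X\tr Y-\tr(XY),\qquad q(X)=q(X,X).
\]
For unit vectors $\nu,\nu'$ we have $q(\nu\otimes\nu,\nu'\otimes\nu')=|\nu\wedge\nu'|^2$, the squared sine of their angle. Moreover, $q(\nu\otimes\nu,Y)$ is the trace of $Y$ on $\nu^\perp$.

\section{Preliminaries on free boundary minimal hypersurfaces}\label{sec:prelim}

\subsection{The double}
Let $\hat M$ be the double of $M$, with the smooth structure given by Fermi coordinates. If $\partial M=\emptyset$, let $\hat M=M$. Near $\partial M$ the doubled metric is $dt^2+g_{|t|}$, hence it is Lipschitz. By the free boundary condition, the double $\hat\Sigma$ is a closed embedded hypersurface of class $C^2$. The conormals of its two halves cancel, so that
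\begin{equation}\label{eq:stat}
\int_{\hat\Sigma}\dv_\Sigma X\,d\mu=0
\end{equation}
for all $C^1$ vector fields $X$ on $\hat M$. The monotonicity formula gives
\begin{equation}\label{eq:density}
C^{-1}r^n\le\mu(B(x,r))\le Cr^n\qquad\text{for }x\in\hat\Sigma
\end{equation}
(see \cite{GJ} and \cite[Corollary~4.5]{CF}). The lower bound also holds for the component of $\hat\Sigma\cap B(x,r)$ through $x$.

\subsection{Rescaled charts and tilt-excess}
Fix a finite atlas of $\hat M$ which consists of Fermi charts near $\partial M$. A \emph{rescaled chart at $(x,r)$} is one of these charts followed by an affine map that sends $x$ to $0$ and $r^{-2}g(x)$ to the Euclidean inner product. On a ball of fixed radius in such a chart, the metric $r^{-2}g$ is $Cr$-close to the Euclidean one in the Lipschitz norm. Since $\Sigma$ is minimal, the Laplacian of the induced metric satisfies
\begin{equation}\label{eq:laplace}
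\big|\Delta_\Sigma f-q(\nu\otimes\nu,\partial^2f)\big|\le Cr\big(|\partial f|+|\partial^2f|\big),
\end{equation}
where $f$ is an ambient function and $\nu$ is now the Euclidean normal.

Fix a Riemannian distance on the bundle of tangent hyperplanes of $\hat M$. We define the \emph{tilt-excess} at $x\in\hat\Sigma$ by
\[
E(x,r)=r^{-2n}\int_{B(x,r)}\int_{B(x,r)}\dist(T_y\Sigma,T_z\Sigma)^2\,d\mu(y)\,d\mu(z).
\]
By \eqref{eq:density}, in a rescaled chart at $(x,r)$ we have
\begin{equation}\label{eq:excess}
C^{-1}\min_{|e|=1}\int_{\hat\Sigma\cap B_{1/2}}|\nu\wedge e|^2\le E(x,r)\le C\min_{|e|=1}\int_{\hat\Sigma\cap B_2}|\nu\wedge e|^2+Cr^2 .
\end{equation}

We say that a hypersurface $Z$ is \emph{$\eta$-close} in $B_1$ to a finite list of hyperplanes, with repetitions allowed, if two conditions hold. First, the points in $B_1$ of either set lie within distance $\eta$ of the other set. Second, the two area measures differ by at most $\eta$ on $1$-Lipschitz functions supported in $B_1$. The notion is extended to other balls by scaling.

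\begin{lemma}\label{lem:planes}
There is $Q_0=Q_0(M,g,\Lambda)$ with the following property. For every $\eta>0$ there is $\eps>0$ such that, if $Z$ is a union of components of $\hat\Sigma\cap B_2$ in a rescaled chart at a scale $r\le\eps$, and $\int_Z|\nu\wedge e|^2\le\eps$ for a unit vector $e$, then $Z$ is $\eta$-close in $B_1$ to at most $Q_0$ hyperplanes orthogonal to $e$.
\end{lemma}

\begin{proof}
Consider a sequence with $\eps\to0$. By \eqref{eq:stat} and \eqref{eq:density}, a subsequence converges to a stationary varifold of bounded mass in $B_2$, and the supports converge too. The limit is integral by Allard's compactness theorem \cite{Allard}, applied to each half of the double. Indeed, the measure of $\partial\Sigma$ is locally bounded, as one sees by testing the first variation with a cutoff function times $\partial_t$. The tangent planes of the limit are orthogonal to $e$. By stationarity it is then invariant under translations orthogonal to $e$, so it is a finite sum of parallel planes.
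\end{proof}

\section{The potential of the hypersurface}\label{sec:potential}

Let $\phi$ be the solution with mean zero of
\[
\Delta\phi=\mu-\frac{\Haus^n(\Sigma)}{\Haus^{n+1}(M)}\quad\text{in }M,\qquad\partial_\nn\phi=0\quad\text{on }\partial M .
\]
The Neumann Green function of $M$ and its gradient are bounded by $Cd(x,y)^{1-n}$ and $Cd(x,y)^{-n}$. Together with \eqref{eq:density}, this gives
\begin{equation}\label{eq:basic}
\sup_M|\phi|\le C,\qquad\int_M|\nabla\phi|^2=-\int\phi\,d\mu\le C,\qquad\fint_{B(x,r)}|\nabla\phi|\le C|\log r| .
\end{equation}

Away from $\partial\Sigma$, the function $\phi$ is continuous and smooth up to $\Sigma$ from each side, and $\partial_\nu\phi$ jumps by $1$ in the direction of $\nu$. Near a point of $\partial\Sigma$, let $\rho$ be the signed distance from a smooth extension of $\Sigma$. Then $\phi-|\rho|/2$ has bounded Laplacian. Its Neumann data are Lipschitz, because $\partial_\nn\rho=0$ on $\partial\Sigma$. So it belongs to $W^{2,p}$ for all $p<\infty$. It follows that $\phi$ is Lipschitz, that $\nabla^2\phi\in L^p(M\setminus\Sigma)$, and that $\phi|_\Sigma$ is $C^1$ with zero conormal derivative. We use these facts only qualitatively.

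\begin{lemma}\label{lem:reilly}
Let $\chi$ and $\ell$ be smooth functions on $M$ with $\partial_\nn\chi=0$ and $\chi\,\partial_\nn\ell=0$ on $\partial M$. Set $f=\phi-\ell$ and $Y=\Delta f\,\nabla f-\nabla_{\nabla f}\nabla f$ on $M\setminus\Sigma$. Then
\[
\int_{M\setminus\Sigma}\Big(\chi\,q(\nabla^2f)-\chi\Ric(\nabla f,\nabla f)+\langle\nabla\chi,Y\rangle\Big)
=\int_{\partial M}\chi\II(\nabla f,\nabla f)-\int_\Sigma f\,\Delta_\Sigma\chi .
\]
For $\chi=1$ and $\ell=0$, this is \eqref{eq:identity}.
\end{lemma}

\begin{proof}
By the Bochner formula, the integrand on the left is $\dv(\chi Y)$. Since $\Sigma$ is minimal, on either side of it we have
\[
\langle Y,\nu\rangle=\partial_\nu f\,\Delta_\Sigma f-\langle\nabla^\Sigma f,\nabla^\Sigma\partial_\nu f\rangle+\langle\nabla_{\nabla^\Sigma f}\nu,\nabla^\Sigma f\rangle .
\]
As $f$ is continuous and $\partial_\nu f$ jumps by the constant $1$, the jump of $\langle Y,\nu\rangle$ is $\Delta_\Sigma f$. On $\partial M$, where $\chi\ne0$, the same computation with $\partial_\nn f=0$ gives $\langle Y,\nn\rangle=\II(\nabla f,\nabla f)$. The claim follows from the divergence theorem and two integrations by parts on $\Sigma$.

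To justify this at $\partial\Sigma$, multiply $\chi$ by a cutoff function $\xi$ that passes from $0$ to $1$ as the distance from $\partial\Sigma$ passes from $s$ to $2s$. The additional terms are $\int_M\chi\langle\nabla\xi,Y\rangle=O(s^{1-2/p})$ and $\int_\Sigma\chi\langle\nabla^\Sigma\xi,\nabla^\Sigma f\rangle$. Both tend to $0$ with $s$, the second because $f|_\Sigma$ is $C^1$ and $\chi\,\partial_\nn f=0$ on $\partial\Sigma$.
\end{proof}

We define the \emph{energy measure} of $\Sigma$ by
\[
\en(U)=\int_{U\setminus\Sigma}\big(|\nabla^2\phi|^2+|\nabla\phi|^2\big)+\int_{U\cap\partial M}|\nabla\phi|^2 .
\]

\begin{proposition}\label{prop:energy}
We have $\en(M)\le C$.
\end{proposition}

\begin{proof}
By \eqref{eq:identity} and \eqref{eq:basic}, it suffices to bound $\int_{\partial M}|\nabla\phi|^2$. Let $\phi_0$ solve $\Delta\phi_0=\mu$ with zero boundary values. Then $\partial_\nn\phi_0=\int P(x,\cdot)\,d\mu(x)$, where $P$ is the Poisson kernel. Writing $t_x=d(x,\partial M)$, we have $P(x,z)\le Ct_x\,d(x,z)^{-n-1}$. Hence, by symmetry and \eqref{eq:density},
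\[
\int_{\partial M}|\partial_\nn\phi_0|^2\le C\iint\frac{(t_x+t_y)\,d\mu(y)\,d\mu(x)}{(t_x+t_y+d(x,y))^{n+1}}
\le C\iint\frac{t_x\,d\mu(y)\,d\mu(x)}{(t_x+d(x,y))^{n+1}}\le C .
\]
The function $\phi-\phi_0$ has bounded constant Laplacian and Neumann data $-\partial_\nn\phi_0$. By the $L^2$ estimate for the Neumann problem, its tangential gradient is bounded in $L^2(\partial M)$. On $\partial M$ this tangential gradient is $\nabla\phi$.
\end{proof}

From now on we work on the double, to which $\phi$, $\mu$ and $\en$ are extended by reflection, and we omit the hats.

\section{The tilt estimate}\label{sec:tilt}

\begin{proposition}\label{prop:tilt}
Let $\Sigma$ be as in Theorem~\ref{thm:main} or, if $\partial M=\emptyset$, any stationary integral $n$-varifold of mass at most $\Lambda$. Then
\[
\iint_{d(y,z)<r}\dist(T_y\Sigma,T_z\Sigma)^2\,d\mu(y)\,d\mu(z)\le Cr^{n+1}.
\]
Consequently, if the points $x_k\in\Sigma$ are $r/2$-separated and $L\ge1$, then
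\begin{equation}\label{eq:sumE}
\sum_kE(x_k,Lr)\le C(L)\,r^{1-n}.
\end{equation}
\end{proposition}

\begin{proof}
For a varifold, $\mu$ is the weight measure and $\phi$ is defined as before. The estimates \eqref{eq:density} and \eqref{eq:basic} still hold.

\emph{Step 1: the boundary layer.} If $\partial M=\emptyset$, set $h=g$ and $\omega=0$. Otherwise, let $\omega$ be the indicator function of $\{|t|<10r\}$. Let $h$ be the smooth metric obtained from $g$ by replacing $g_{|t|}$ with $g_{\sigma(t)}$, where $\sigma\ge0$ is smooth, equals $|t|$ for $|t|\ge r$, and satisfies $|\sigma'|\le1$, $|\sigma''|\le C/r$. Then $|h-g|\le Cr\omega$, the two connections differ by at most $C\omega$, and the curvature of $h$ is at most $C(1+\omega/r)$.

Set $m(x)=\fint_{B(x,10r)}|\nabla\phi|$. We claim that
\begin{equation}\label{eq:layer}
\int_M\Big(1+\frac\omega r\Big)m^2+\int(r+\omega)\,m\,d\mu\le C .
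\end{equation}
The terms without $\omega$ are bounded by \eqref{eq:basic}, \eqref{eq:density} and Fubini's theorem. For the others, let $B$ be a ball of radius $50r$ centered on $\partial M$. The field $\nabla\phi$ has bounded variation, with a jump of size $1$ along $\Sigma$. So the Poincar\'e and trace inequalities give
\[
\fint_B|\nabla\phi|\le C\fint_{B\cap\partial M}|\nabla\phi|+Cr^{-n}\mu(B)+Cr\fint_{B\setminus\Sigma}\big(|\nabla^2\phi|+|\nabla\phi|\big).
\]
Let the center of $B$ range over a maximal $r$-separated subset of $\partial M$. Then Proposition~\ref{prop:energy} and \eqref{eq:density} yield $\sum_Br^n(\fint_B|\nabla\phi|)^2\le C$. This gives \eqref{eq:layer}.

\emph{Step 2: mollification.} In the rest of the proof all operations refer to $h$. Fix a smooth function $k\ge0$, equal to $1$ on $[0,2]$ and supported in $[0,3)$. For a tensor-valued distribution $F$, set
\[
F_r(x)=\int k_r(x,y)\,P_{y\to x}F(y)\,dy,\qquad k_r(x,y)=r^{-n-1}k(d(x,y)/r),
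\]
where $P_{y\to x}$ is parallel transport along the minimizing geodesic. This operator is self-adjoint and commutes with traces. We have $\nabla_xk_r=-P_{y\to x}\nabla_yk_r$. Also, the covariant derivatives of $P_{y\to x}$ are bounded by $Cr$ times the curvature nearby. An integration by parts thus shows that
\begin{equation}\label{eq:comm}
|\nabla(F_r)-(\nabla F)_r|\le C(r+\omega)\,|F|_r .
\end{equation}

Let $V=(\nabla\phi)_r$, so that $|V|+|V|_r+r|\nabla(V_r)|\le Cm$. If $\partial M=\emptyset$, let $N=\nu\otimes\nu\,\mu$. Otherwise, let $N$ be the singular part of the distributional Hessian of $\phi$, which is $(1+O(r\omega))\,\nu\otimes\nu\,\mu$. Setting $R=\nabla V-N_r$, we have
\begin{equation}\label{eq:expand}
q(N_r)=2q(N_r,\nabla V)-q(\nabla V)+q(R).
\end{equation}

\emph{Step 3: the three terms.} By \eqref{eq:stat} and the comparison between $h$ and $g$, every vector field $X$ satisfies
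\[
\Big|\int q(N,\nabla X)\Big|\le C\int\omega\,(|X|+r|\nabla X|)\,d\mu .
\]
Taking $X=V_r$ and using \eqref{eq:comm} and \eqref{eq:layer}, we obtain
\[
\int q(N_r,\nabla V)=\int q\big(N,(\nabla V)_r\big)\le C\int(r+\omega)\,m\,d\mu\le C .
\]
Next, $\int q(\nabla V)=\int\Ric_h(V,V)$, which is bounded in absolute value by \eqref{eq:layer}.

Finally, $q(R)\le(\tr R)^2+|R^a|^2$, where $R^a$ is the antisymmetric part of $R$. By \eqref{eq:comm}, we have $|R^a|\le Cm$ and $\tr R=(\Delta\phi-\tr N)_r+O(m)$. The distribution $\Delta\phi-\tr N$ is a bounded constant if $\partial M=\emptyset$. Otherwise it is bounded in $L^2$ by Proposition~\ref{prop:energy}. So $\int q(R)\le C$.

We conclude from \eqref{eq:expand} that $\int q(N_r)\le C$. On the other hand,
\[
q(N_r)(x)\ge\frac12\iint k_r(x,y)\,k_r(x,z)\,|P_{y\to x}\nu(y)\wedge P_{z\to x}\nu(z)|^2\,d\mu(y)\,d\mu(z).
\]
The Christoffel symbols of $h$ are bounded in our atlas. Hence $\dist(T_y\Sigma,T_z\Sigma)\le C|P_{y\to x}\nu(y)\wedge P_{z\to x}\nu(z)|+Cr$ in this integral. Integrating in $x$ proves the first statement. The second follows because the balls $B(x_k,Lr)$ have bounded overlap.
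\end{proof}

\section{Flatness from small energy}\label{sec:flat}

We now show that a ball where $\Sigma$ is not flat carries energy. For two crossing hyperplanes the potential is piecewise affine, so embeddedness is essential here. It enters through Lemma~\ref{lem:reilly}. We first need a fact on convex functions.

\begin{lemma}\label{lem:convex}
Let $\Phi\colon\R^{n+1}\to\R$ be convex. Suppose that every compact set is contained in $\{\chi>0\}$ for some $0\le\chi\in C_c^\infty(\R^{n+1})$ with $\int\Phi\,q(\partial^2\Phi,\partial^2\chi)=0$. Then $\Phi$ is the sum of an affine function and a function of one linear coordinate.
\end{lemma}

\begin{proof}
Let $\Phi_i\to\Phi$ be standard mollifications. Two integrations by parts give
\[
\int\chi\,q(\partial^2\Phi_i)=\int\Phi_i\,q(\partial^2\Phi_i,\partial^2\chi)\to0 .
\]
For a two-dimensional subspace $\Pi$, we have $0\le\det(\partial^2\Phi_i|_\Pi)\le q(\partial^2\Phi_i)$. By Fatou's lemma and the weak continuity of Monge--Amp\`ere measures, the restriction of $\Phi$ to almost every translate of $\Pi$ has zero Monge--Amp\`ere measure. The domain of the Legendre transform of such a restriction is a convex set with empty interior, so it lies in a line. Therefore the restriction is affine along some line.

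A convex function on $\R^{n+1}$ that is affine along a line is affine, with the same slope, along all parallel lines. The directions of such lines thus form a subspace. This subspace meets every $\Pi$ nontrivially, so its codimension is at most one.
\end{proof}

\begin{proposition}\label{prop:flat}
For every $\eps>0$ there is $\delta=\delta(M,g,\Lambda,\eps)>0$ such that, if $x\in\Sigma$, $r\le\delta^2$ and $E(x,r)\ge\eps$, then $\en(B(x,r/\delta))\ge\delta r^{n-1}$.
\end{proposition}

\begin{proof}
Suppose that $\Sigma_i,x_i,r_i$ violate the statement with $\delta=1/i$. We pass to subsequences freely. If $d(x_i,\partial M)/r_i\to\infty$, we use rescaled charts at $(x_i,r_i)$. Otherwise we center them at the nearest boundary point, and choose them compatibly with the reflection.

Let $f_i=r_i^{-1}(\phi_i-\ell_i)$, where $\phi_i$ is the potential of $\Sigma_i$ and $\ell_i$ is the affine function for which $f_i$ and $\partial f_i$ have mean zero on $B_1$. In the boundary case $\ell_i$ is even, so it satisfies the Neumann condition. In the rescaled charts,
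\[
\partial^2f_i=(1+o(1))\,\nu\otimes\nu\,\mu_i+R_i,\qquad R_i\to0\text{ in }L^2_{loc},
\]
by our assumption on the energy. So $f_i$ is bounded in $W^{1,1}_{loc}$. By \eqref{eq:basic}, the gradient of $\ell_i$ in the original metric is $O(|\log r_i|)$. Hence, in the rescaled metric, $\Delta f_i=\mu_i+O(r_i|\log r_i|)$. By \eqref{eq:density} and elliptic estimates, $f_i$ is bounded in $C^{0,1/2}_{loc}$ and in $H^1_{loc}$. Thus $f_i\to\Phi$ locally uniformly and
\begin{equation}\label{eq:limit}
\nu\otimes\nu\,\mu_i\rightharpoonup\partial^2\Phi .
\end{equation}
In particular, $\Phi$ is convex on $\R^{n+1}$.

Apply Lemma~\ref{lem:reilly} to $f_i$ in the rescaled metric, with a fixed $\chi\in C_c^\infty$, taken even in the boundary case. Off $\Sigma_i$, the Hessian of $f_i$ tends to $0$ in $L^2_{loc}$. Its gradient is bounded in $L^2_{loc}$, and the Ricci curvature tends to $0$. So the left-hand side tends to $0$. The integral over $\partial M$ is at most a constant times $r_i^{1-n}\en_i(B(x_i,ir_i))+r_i|\log r_i|^2$, which also tends to $0$. Therefore $\int f_i\,\Delta_{\Sigma_i}\chi\,d\mu_i\to0$. By \eqref{eq:laplace} and \eqref{eq:limit}, this means that
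\[
\int\Phi\,q(\partial^2\Phi,\partial^2\chi)=0 .
\]
By Lemma~\ref{lem:convex}, $\partial^2\Phi$ is a scalar measure times $e\otimes e$ for a unit vector $e$. Then \eqref{eq:limit} shows that $\int_K|\nu\wedge e|^2\,d\mu_i\to0$ for all compact sets $K$. By \eqref{eq:excess}, this contradicts $E(x_i,r_i)\ge\eps$.
\end{proof}

\section{Separating the sheets}\label{sec:sheets}

\subsection{Setting and choice of parameters}\label{sec:setting}
Let $Q_0$ be as in Lemma~\ref{lem:planes} and set $\kappa=1/(20Q_0)$. We choose, in this order, constants $\kappa\gg\eta\gg\eps\gg\eps_1$ and a large constant $L$, all depending only on $(M,g,\Lambda)$. Given $x_0\in\Sigma$ and $r>0$, put
\[
E=E(x_0,1000r),\qquad D=r^{1-n}\en(B(x_0,Lr)).
\]
We assume that $r\le\eps_1$ and $E\le\eps_1$, and we work in a rescaled chart at $(x_0,r)$. Points are written as $(y,z)\in\R^n\times\R$, and $\pi(y,z)=y$. After a rotation, $\int_{\Sigma\cap B_{400}}|\nu\wedge e_{n+1}|^2\le CE$.

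By Lemma~\ref{lem:planes}, $\Sigma$ is as close as we wish in $B_{200}$ to at most $Q_0$ horizontal planes. Choose $a\in[1,2]$ so that these planes have distance at least $\kappa$ from $\{z=\pm a\}$, and let
\[
Z=\Sigma\cap\big(B^n_{100}\times(-a,a)\big).
\]
Then $Z$ contains $\Sigma\cap B_1$ and is properly embedded in $B^n_{100}\times\R$. It is close to $Q$ horizontal planes, for some $1\le Q\le Q_0$. Define the closed set
\[
G=\Big\{y\in\overline{B^n_5}:\int_{Z\cap\pi^{-1}(B^n_s(y))}|\nu\wedge e_{n+1}|^2\le\eps s^n\ \text{ for all }s\le90\Big\}.
\]

\subsection{Lipschitz approximation}
The next lemma is a form of Almgren's Lipschitz approximation \cite{Almgren} (see also \cite{Schatzle}). We recall the argument, since we need property (iii).

\begin{lemma}\label{lem:lip}
The following hold.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item $\Haus^n(B_5^n\setminus G)\le CE$, and $\Haus^n(Z\cap\pi^{-1}(B^n_s(y)))\le Cs^n$ for $y\in G$ and $s\le20$.
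\item $Z\cap\pi^{-1}(G)$ is the union of the graphs $\Gamma_1,\dots,\Gamma_Q$ of $1$-Lipschitz functions $u_1>\dots>u_Q$ on $G$. The tangent planes of $Z$ along these graphs are not vertical.
\item For $y\in G$ and $s\le20$, the part of $Z$ over $B^n_s(y)$ is $C\eta$-close, at scale $s$, to the planes $\{z=u_j(y)\}$, $j=1,\dots,Q$. Here $C$ is independent of $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first estimate in (i) is the weak $(1,1)$ inequality for the maximal function. Let $y\in G$. Lemma~\ref{lem:planes} applies to $Z$ in all balls of radius at most $90$ centered on $\pi^{-1}(y)$. Suppose that the part of $Z$ over $B^n_s(y)$ is $\eta$-close, at scale $s$, to $Q$ horizontal planes. This is true for $s=20$. By the lemma, the part over $B^n_{s/2}(y)$ is $\eta$-close to horizontal planes at scale $s/2$. Comparing the measures, we see that there are again $Q$ of them, and that the ordered heights change by at most $C\eta s$.

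By induction, the heights converge as $s\to0$ to numbers $u_j(y)$. This gives (iii) and the second estimate in (i). The points $(y,u_j(y))$ form $Z\cap\pi^{-1}(y)$. They are distinct, and the tangent planes there are almost horizontal, because $Z$ is embedded and of class $C^2$. Applying (iii) at two points $y,y'\in G$, with $s=2|y-y'|$, gives $|u_j(y)-u_j(y')|\le C\eta|y-y'|$.
\end{proof}

\subsection{Cutoff functions for the sheets}

\begin{proposition}\label{prop:cut}
For each $j=1,\dots,Q$ there is a locally Lipschitz function $\psi_j$ on $Z'=Z\cap\pi^{-1}(B_3^n)$, with values in $[0,1]$, which vanishes on $\Gamma_i\cap Z'$ for $i\ne j$ and satisfies
\[
\int_{Z'}|\nabla\psi_j|+\int_{\Gamma_j\cap Z'}(1-\psi_j)\le CD .
\]
\end{proposition}

\begin{proof}
Call $x\in Z'$ \emph{flat} if, for every $s\le8$, there is a unit vector $e_s$ with
\[
\int_{Z\cap B_{10s}(x)}|\nu\wedge e_s|^2\le\eps(10s)^n .
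\]
Then $Z$ is $\eta$-close in $B_{5s}(x)$ to at most $Q_0$ planes orthogonal to $e_s$. By the lower density bound, $e_s$ is determined up to a sign and an error $C\sqrt\eps$. We fix the signs by requiring that $e_8$ be close to $e_{n+1}$, and that $e_s$ be close to $e_{s'}$ whenever $s'\le s\le4s'$. Over many scales, $e_s$ may rotate by a large angle.

\emph{Step 1: the level of a flat point.} We count the sheets above a flat point $x$ scale by scale. Say that $s$ is \emph{clear} if $x+se_s$ has distance more than $\kappa s$ from $Z$. The scale $8$ is clear. By the choice of $\kappa$, every interval $[s,2s]$ with $s\le4$ contains a clear scale. For clear scales $s'<s\le4s'$, let $c(s',s)$ be the number of approximating planes at scale $s$, with multiplicity, that separate $x+s'e_{s'}$ from $x+se_s$.

Equivalently, $c(s',s)$ is the integer nearest to the normalized area of $Z$ in the cylinder of radius $s$, with axis $x+\R e_s$, between the heights $s'$ and $s$. The two bases of this cylinder are at distance at least $\kappa s'/2$ from $Z$. Hence $c(s',s)$ does not depend on the choice of the approximating planes, and it does not change if $x/s$ or the vectors $e_s,e_{s'}$ are moved by a small fraction of $\kappa$. For the same reason,
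\[
c(s'',s)=c(s'',s')+c(s',s)\qquad\text{for clear scales }s''<s'<s\le4s''.
\]
Choose clear scales $8=s_0>s_1>\dots\to0$ with $s_i\le4s_{i+1}$, and define
\[
\operatorname{lev}(x)=1+\sum_{i\ge0}c(s_{i+1},s_i).
\]
Since $\Sigma$ is compact, embedded and $C^2$, all terms vanish below a positive scale which depends on $\Sigma$ but not on $x$. By passing to a common refinement, we see that the sum does not depend on the sequence $(s_i)$. Each of the finitely many remaining terms is stable under small displacements of $x$. So $\operatorname{lev}$ is locally constant on the set of flat points.

A point $x=(y,u_j(y))\in\Gamma_j\cap Z'$ is flat, with $e_s=e_{n+1}$ for all $s$. By Lemma~\ref{lem:lip}(iii), $c(s',s)$ is the number of indices $i$ with $s'<u_i(y)-u_j(y)<s$. Thus $\operatorname{lev}=j$ on $\Gamma_j\cap Z'$.

\emph{Step 2: the other points.} If $x\in Z'$ is not flat, then by \eqref{eq:excess} there is $s\le8$ with $E(x,30sr)\ge\eps/C$. By Proposition~\ref{prop:flat}, $x$ is then the center of a ball, of radius $\rho\le C$ in the rescaled chart, whose energy is at least $C^{-1}(\rho r)^{n-1}$. For $L$ large, these balls lie in $B(x_0,Lr)$. Their radii are bounded below by a positive number depending on $\Sigma$. By the Vitali covering lemma, the points that are not flat are covered by finitely many open balls $B_{\rho_k}(x_k)$ with
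\[
\rho_k\le C,\qquad\sum_k\rho_k^{n-1}\le CD .
\]
Let $\psi$ be the minimum of the standard cutoff functions that vanish on $B_{\rho_k}(x_k)$ and equal $1$ outside $B_{2\rho_k}(x_k)$. By \eqref{eq:density}, $\int_{Z'}(|\nabla\psi|+1-\psi)\le CD$. Set $\psi_j=\psi$ at the flat points of level $j$, and $\psi_j=0$ elsewhere. By Step 1, this function has the required properties.
\end{proof}

\section{The curvature of a single sheet}\label{sec:single}

\begin{proposition}\label{prop:local}
In the setting of Section~\ref{sec:setting}, and in the rescaled metric,
\[
\Haus^n\big(\{x\in\Sigma\cap B_1:|A|(x)>1\}\big)\le C(D+E+r).
\]
\end{proposition}

\begin{proof}
Consider the Whitney cubes $K$ of $\R^n\setminus G$ that meet $B_4^n$. They are small, since $\Haus^n(B_5^n\setminus G)\le C\eps_1$. By Lemma~\ref{lem:lip}(i),
\begin{equation}\label{eq:whitney}
\Haus^n(Z\cap\pi^{-1}(K))\le C\Haus^n(K),\qquad\text{hence}\qquad\Haus^n\big(Z\cap\pi^{-1}(B^n_4\setminus G)\big)\le CE .
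\end{equation}
So it suffices to prove the estimate on each $\Gamma_j$. Fix $j$ and extend $u_j$ to a $1$-Lipschitz function $u\colon\R^n\to[-2,2]$. Almost everywhere on $G$, its graph is tangent to $Z$. Therefore $\int_{B^n_3}|\partial u|^2\le CE$.

\emph{Step 1: a comparison function.} Let $v$ minimize
\[
\int_{B_3^n}\tfrac12|\partial v|^2+|v-u|
\]
among the functions with the same boundary values as $u$. Then $|v|\le2$ and
\begin{equation}\label{eq:v}
|\Delta v|\le1,\qquad\Delta v=\sign(v-u)\ \text{ on }\{v\neq u\},\qquad\int_{B_3^n}|\partial v|^2+|v-u|\le CE .
\end{equation}
In particular, $v$ is bounded in $C^1(B^n_{5/2})$ and in $W^{2,p}(B^n_{5/2})$ for each $p<\infty$. Fix $\chi\in C_c^\infty(B^n_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1^n$. Set
\[
U=\int_{\{v\ne u\}}\chi^2,\qquad W=\int\chi^2|\partial^2v|^2,\qquad\mathcal R=E+r+\sqrt{(E+r)W}.
\]
We will show that $U+W\le C(D+\mathcal R)$.

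Over the complement of $G$, the hypersurface $Z$ may be steep, so we first regularize $v$ there by Whitney's procedure. Let $\tilde v=v$ on $G$ and $\tilde v=\sum_K\theta_K\ell_K$ off $G$. Here $(\theta_K)$ is the usual partition of unity, and $\ell_K$ is the affine function such that $v-\ell_K$ and its gradient have mean zero on $K$. By the Poincar\'e inequality, near $\overline{B_2^n}$ the function $\tilde v$ is in $W^{2,p}$ and is bounded in $C^1$. It satisfies $\partial^2\tilde v=\partial^2v$ almost everywhere on $G$, and
\[
\sup_K|\partial^2\tilde v|\le C\fint_{K^*}|\partial^2v|,
\]
where $K^*$ is the union of the Whitney cubes that touch $K$. On $K^*$ we have $\sup_K\chi^2\le2\chi^2+C(\operatorname{diam}K)^2$. Moreover, $(\operatorname{diam}K)^2\fint_{K^*}|\partial^2v|\le C$ by the $W^{2,n}$ bound. So \eqref{eq:whitney} gives
\begin{equation}\label{eq:off}
\int_{Z\setminus\pi^{-1}(G)}\chi^2\big(1+|\partial^2\tilde v|\big)\le C\int_{B^n_3\setminus G}\big(1+\chi^2|\partial^2v|\big)\le C\mathcal R .
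\end{equation}

\emph{Step 2: Kato's inequality.} Consider the function $\zeta=z-\tilde v(y)$ on the part of $Z$ over $B_2^n$. It is locally of class $W^{2,p}$, because $\tilde v$ is smooth off $G$ and $Z$ is locally a graph near its points over $G$. Also, $|\zeta|+|\nabla\zeta|\le C$. By \eqref{eq:laplace}, we have $|\Delta_\Sigma\zeta|\le C(1+|\partial^2\tilde v|)$ almost everywhere, and
\begin{equation}\label{eq:on}
|\Delta_\Sigma\zeta+\Delta v|\le\beta:=C\big(|\partial u|^2+r\big)\big(1+|\partial^2v|\big)\qquad\text{a.e.\ on }\Gamma_j .
\end{equation}
Note that $\int_G\chi^2\beta\le C\mathcal R$, since $|\partial u|\le1$.

We test Kato's inequality $\Delta_\Sigma|\zeta|\ge\sign(\zeta)\Delta_\Sigma\zeta$ with $\psi_j\chi^2$. This gives
\begin{align*}
\int_Z\psi_j\chi^2\sign(\zeta)\,\Delta_\Sigma\zeta
&\le-\int_Z\chi^2\langle\nabla\psi_j,\nabla|\zeta|\rangle+\int_Z|\zeta|\dv_\Sigma\big(\psi_j\nabla^\Sigma\chi^2\big)\\
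&\le C\int_{Z'}|\nabla\psi_j|+C\int_{Z\cap\pi^{-1}(B_2^n)}\psi_j|\zeta|\ \le\ C(D+E).
\end{align*}
In the last step we used Proposition~\ref{prop:cut}, \eqref{eq:whitney} and \eqref{eq:v}. Indeed, over $G$ the function $\psi_j$ vanishes outside $\Gamma_j$, and $\zeta=u-v$ on $\Gamma_j$.

By \eqref{eq:v} and \eqref{eq:on}, on $\Gamma_j$ we have $\sign(\zeta)\Delta_\Sigma\zeta\ge\mathbf 1_{\{v\ne u\}}-\beta$. The part of the left-hand side above that does not lie over $G$ is controlled by \eqref{eq:off}. Using also the bound for $\int(1-\psi_j)$ in Proposition~\ref{prop:cut}, we conclude that
\begin{equation}\label{eq:U}
U\le C(D+\mathcal R).
\end{equation}

\emph{Step 3: conclusion.} We have $\Delta_\Sigma\zeta=0$ almost everywhere on $\{\zeta=0\}$. So \eqref{eq:v} and \eqref{eq:on} give $|\Delta v|^2\le|\Delta v|\le\beta$ almost everywhere on $G\cap\{v=u\}\cap B^n_2$. Integrating by parts, we find
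\[
W\le C\int\chi^2|\Delta v|^2+C\int_{B_2^n}|\partial v|^2\le C(U+\mathcal R).
\]
Together with \eqref{eq:U}, this shows that $U+W\le C(D+\mathcal R)$. Since $W$ is finite, we can absorb the square root in $\mathcal R$ and obtain
\[
U+W\le C(D+E+r).
\]

At almost every point of $\Gamma_j$ over $\{v=u\}$, the hypersurface $Z$ and the graph of $v$ agree to second order. Hence $|A|\le C(|\partial^2v|+r)$ there. By Chebyshev's inequality, the part of $\Gamma_j$ over $B_1^n$ where $|A|>1$ has measure at most $C(U+W)$. This completes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the area bound, we may assume that $r=1/\tau$ is small. Let $\{x_k\}$ be a maximal $r/2$-separated subset of $\Sigma$. By \eqref{eq:density} it has at most $Cr^{-n}$ elements. Let $E_k$ and $D_k$ be the quantities of Section~\ref{sec:setting} at $x_k$. We have
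\[
\mu\big(\{|A|>\tau\}\cap B(x_k,r/2)\big)\le Cr^n(D_k+E_k+r).
\]
This is Proposition~\ref{prop:local} if $E_k\le\eps_1$, and it follows from \eqref{eq:density} otherwise. By Proposition~\ref{prop:energy} and bounded overlap, $\sum_kD_k\le Cr^{1-n}$. By \eqref{eq:sumE}, $\sum_kE_k\le Cr^{1-n}$. Summing over $k$ gives $\mu(\{|A|>\tau\})\le Cr$. The $L^p$ bound follows by integrating in $\tau$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Here we distinguish again between $\Sigma$ and $\hat\Sigma$. Integrating the estimate of Theorem~\ref{thm:main} against $\tau^{n-1}\,d\tau$, we get
\[
\int_\Sigma(1+|A|)^n\le C(1+\max|A|)^{n-1}.
\]
Fix a smooth embedding of $\hat M$ in a Euclidean space. There, the second fundamental form of $\hat\Sigma$ is bounded by $C(1+|A|)$. By the Chern--Lashof inequality \cite{CL}, the total Betti number of $\hat\Sigma$ is at most $C\int_\Sigma(1+|A|)^n$. Since $\Sigma$ is a retract of $\hat\Sigma$, the same holds for $\Sigma$. It then holds for $\partial\Sigma$ by the Mayer--Vietoris sequence. This proves (i).

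For (ii), we use the inequality $\ind(\Sigma)\le C\int_\Sigma(1+|A|)^n$. It is due to Cheng--Tysk \cite{CT} for $n\ge3$. For $n=2$ it follows from the bound of Ejiri--Micallef \cite{EM} for the index in terms of area and genus, and from the Gauss--Bonnet theorem.

Finally, let $n=2$. By the Gauss--Bonnet theorem, the bound $\Haus^1(\partial\Sigma)\le C$ and \cite[Theorem~1.1]{CF}, we have $\int_\Sigma|A|^2\le C(1+b_1(\Sigma))\le CT$, where $T=2+\ind(\Sigma)$. Hence
\[
\int_\Sigma|A|\le\Lambda+\int_1^T\frac C\tau\,d\tau+\frac1T\int_\Sigma|A|^2\le C\log T .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
We may assume that $I=1+\ind(\Sigma)$ is finite. We use two known facts. There are $\bar r,\eps_0>0$, depending only on $(M,g,\Lambda)$, such that, if $x\in\Sing(\Sigma)$, $r\le\bar r$ and $\Sigma$ is stable in $B(x,r)$, then
\begin{equation}\label{eq:known}
E(x,r)\ge\eps_0\qquad\text{and}\qquad\Haus^{n-7}\big(\Sing(\Sigma)\cap B(x,r/2)\big)\le Cr^{n-7}.
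\end{equation}
The first is the sheeting theorem \cite[Theorem~1]{SS}: by the proof of Lemma~\ref{lem:planes}, small excess makes $\Sigma$ close to a multiple of a plane in a smaller ball around $x$, and a stable hypersurface is then smooth at $x$. The second is the stable version of \cite[Theorem~1.6]{NV} used in \cite[Section~5]{Song}.

For $x\in\Sing(\Sigma)$, let $s(x)$ be the supremum of the radii $r\le\bar r$ such that $\Sigma$ is stable in $B(x,r)$. There are fewer than $I$ pairwise disjoint unstable balls, so $s$ vanishes at finitely many points at most. For $r=2^{-k}\bar r$, $k\ge0$, let $N_r$ be the cardinality of a maximal $r/2$-separated subset of
\[
\{x\in\Sing(\Sigma):r\le s(x)<2r\}.
\]
By \eqref{eq:sumE} and the first part of \eqref{eq:known}, we have $N_r\le Cr^{1-n}$. For $k\ge1$, the balls of radius $2r$ around these points are unstable, and a definite fraction of them are pairwise disjoint. So we also have $N_r\le CI$ for all $k\ge0$. By the second part of \eqref{eq:known},
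\[
\Haus^{n-7}(\Sing(\Sigma))\le C\sum_{r=2^{-k}\bar r}\min\{Ir^{n-7},\,r^{-6}\}.
\]
Since $n\ge8$, the terms decay geometrically on both sides of $r=I^{-1/(n-1)}$. Hence the sum is at most $CI^{6/(n-1)}$.
\end{proof}

\end{document}
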